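\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hN}{\widehat N}

\begin{document}

\title{\bf The asymptotics of increasing subsequences with an arbitrary diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heaviest increasing chain of a planar Poisson process whose
points near the diagonal are replaced by an arbitrary i.i.d.\ sequence of
weighted configurations with finite moments. In the square we find all
limiting distributions. The limit is the GUE Tracy--Widom distribution if the
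diagonal leaves the law of large numbers unchanged, and it is normal
otherwise. In the triangle, which corresponds to random involutions, we show
that every diagonal has three regimes, as Baik and Rains found for Poisson
fixed points. The limit is the GSE Tracy--Widom distribution at every strength
below a critical value, and normal at every strength above it. At the critical
value the scaled weight is tight and every limit point differs from the GSE
law. The only exact results used are the one-point limit theorems for
permutations and for involutions without fixed points. The proof is a
multiscale resampling argument along the geodesics of the perturbed model.
\end{abstract}

\section{Introduction}

\subsection*{Random involutions}

Let $L_n$ be the length of the longest increasing chain of a Poisson process
of unit intensity in the square $[0,n]^2$. This is the Poissonized length of
the longest increasing subsequence of a random permutation. Baik, Deift and
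Johansson \cite{BDJ} proved that $(L_n-2n)/n^{1/3}$ has the limiting
distribution $F_2$ of the largest GUE eigenvalue.

For involutions the square is replaced by the triangle below the diagonal, and
the fixed points form a Poisson process on the diagonal, with $\alpha n$
points on average. Baik and Rains \cite{BR} proved that
\begin{equation}\label{BRthm}
 \frac{L_n-2n}{n^{1/3}}\Rightarrow F_4\quad(\alpha<1),\qquad
 \frac{L_n-2n}{n^{1/3}}\Rightarrow F_1\quad(\alpha=1).
\end{equation}
For $\alpha>1$ the limit of $L_n/n$ exceeds $2$ and the fluctuations are
normal. We call a model \emph{pinned} when $\lim L_n/n>2$.

Baik and Rains interpret the fixed points as a distinguished line in a planar
maximization problem. From this point of view it should not matter that the
line carries a Poisson process. Indeed \eqref{BRthm} is an instance of the
depinning transition predicted by Kardar \cite{Ka}. The transition has since
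been established for growth models, exclusion processes and polymers; see
\cite{SI,BBCS,He,IMS}. In each of these works the boundary is matched to the
bulk so as to produce an exact formula. The formula is lost if the diagonal
points are equally spaced, or carry general random weights. One can still
treat a diagonal that is dominated by a subcritical solvable one, and Ginsburg
\cite{G} proved normal fluctuations for general pinned lattice models. We know
of no result that reaches the critical point of an unsolvable diagonal from
below. The difficulty is to exclude an intermediate phase, in which the
diagonal changes the limiting distribution but not the law of large numbers.

We prove that there is no such phase. Put any i.i.d.\ sequence of weighted
configurations along the diagonal, and multiply its weights by $u$. Then there
is $u_c\in(0,\infty)$ such that the limit is $F_4$ for every $u<u_c$ and
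normal for every $u>u_c$. A third behavior occurs at $u=u_c$ and nowhere else
(Theorem \ref{triangle}). We expect the critical limit to be $F_1$, but we do
not prove this.

\subsection*{Random permutations}

In the square no exact solution is known even for a Poisson diagonal. The
longest chain has of order $n^{1/3}$ points within bounded distance of the
diagonal. To first order, therefore, a change of the diagonal has an effect of
the same size as the fluctuations. This is the marginal case of Tang and
Lyuksyutov \cite{TL}. Basu, Sidoravicius and Sly \cite{BSS} solved the slow
bond problem by showing that extra Poisson points of any positive density pin
the chain. Sarkar, Sly and Zhang \cite{SSZ} showed, for exponential weights,
that the resulting change of the growth rate is smaller than any power of the
perturbation.

These results leave open the limiting distribution when the chain is not
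pinned. The simplest example is obtained by deleting all points within
distance one of the diagonal. The first order count suggests a new limit law,
depending continuously on the diagonal. We prove instead that for every
diagonal
\begin{equation}\label{iff}
 \frac{L_n-2n}{n^{1/3}}\Rightarrow F_2
 \qquad\text{if and only if}\qquad \frac{\E L_n}{n}\to2,
\end{equation}
and that the limit is normal in all other cases (Theorems \ref{square} and
\ref{normal}). The diagonal need not be weak, and may attract in some places
and repel in others. Diagonals on the boundary of the pinned region are
included. Thus the critical case of \eqref{BRthm} has no counterpart without
the symmetry.

\bigskip

The proofs rest on one estimate. Let $A$ and $B$ be two unpinned models, and
suppose that on the scale $r$ the model $B$ gains an amount of order $r^{1/3}$
over $A$ with positive probability. We show that a positive fraction of the
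approaches of the $A$-geodesic to within $r^{2/3}$ of the diagonal allow a
detour which realizes this gain. Detours on different scales are disjoint, and
their total gain is $O(n^{1/3})$. On the other hand, if the diagonal of $A$
affects the fluctuations, then its geodesic makes at least $c(n/r)^{1/3}$ such
approaches on every scale. The two statements are incompatible when there are
many scales. Convexity in $u$ supplies the required model $B$.

The idea of adding detours over many scales, and that of averaging over
translations of the diagonal, are due to \cite{BSS}, where they are applied to
the geodesic of the solvable model. Here the geodesic belongs to a model with
no exact formula and no transversal translation invariance. Its approaches to
the diagonal are rare, and the main task is to show that they are not confined
to atypical regions. Local modification along a geodesic goes back to van den
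Berg and Kesten \cite{vdBK}. Our selection of good scales is in the spirit of
Kesten's separation of arms \cite{Ke}.

Section \ref{sec:dist} recalls the two exact results that we use, and Section
\ref{sec:results} states the theorems. Section \ref{sec:est} contains
estimates for passage times. The two main propositions are stated in Section
\ref{sec:visits}, and the theorems for unpinned models are deduced from them
in Section \ref{sec:pf}. Section \ref{sec:pinned} treats pinned models. The
resampling analysis which proves the propositions is in Section
\ref{sec:resample}.

\medskip
\noindent{\bf Notational remarks.} We write $\|\cdot\|_\nu$ for the $L^\nu$
norm. A bound containing $\nu$ holds for every finite $\nu\ge1$. Constants
$c,C,C_\nu$ may change from line to line. They depend on the diagonal only
through its width and through upper bounds on the moments of its mass.

\section{Limiting distribution functions}\label{sec:dist}

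Let $v$ solve $v''=2v^3+xv$ with $v\sim\operatorname{Ai}$ at $+\infty$, and
put $\mu(x)=\frac12\int_x^\infty v$. In the normalization of \cite{BR},
\[
 F_2(x)=\exp\Bigl(-\int_x^\infty(s-x)v(s)^2ds\Bigr),\quad
 F_1=F_2^{1/2}e^{-\mu},\quad F_4=F_2^{1/2}\cosh\mu .
\]
These are distribution functions, and each is strictly less than $1$
everywhere.

\begin{thm}[\cite{BDJ,BR}]\label{input}
Let $\ell^\square_s$ and $\ell^\triangle_s$ be the lengths of the longest
chains of a Poisson process of unit intensity in $[0,s]^2$ and in
$\{0\le b\le a\le s\}$. Then $(\ell^\square_s-2s)/s^{1/3}\Rightarrow F_2$ and
$(\ell^\triangle_s-2s)/s^{1/3}\Rightarrow F_4$. Both families are bounded in
every $L^\nu$ for $s\ge1$.
\end{thm}

For a fixed number of points these are Theorems 1.1 and 1.2 of \cite{BDJ}, and
Theorems 3.1 and 3.3 of \cite{BR} with $\alpha=0$. The Poisson versions follow
by conditioning on the number $N$ of points, since $\sqrt N-\sqrt{\E N}$ is
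bounded in every $L^\nu$.

\section{Statement of results}\label{sec:results}

We give the point $(a,b)$ the coordinates $x=(a-b)/2$ and $t=(a+b)/2$, and
call $t$ its time. The \emph{domain} is either the plane or the half-plane
$\{x\ge0\}$. Fix $w\ge0$ and let $\Sigma$ be the part of the domain with
$|x|\le w$. Let $\omega^\circ$ be a Poisson process with intensity $da\,db$ in
the rest of the domain, each point having mass one.

\begin{defn}
A \emph{defect} is a random nonnegative atomic measure $\zeta$ on $\Sigma$,
independent of $\omega^\circ$. We require that its restrictions to the cells
$\Sigma\cap\{k-1<t\le k\}$, $k\in\Z$, are i.i.d.\ up to translation, have
finitely many atoms, and have total mass with all moments finite. The
corresponding \emph{model} is $\omega=\omega^\circ+\zeta$.
\end{defn}

The defect may be zero, or deterministic and periodic. In the plane the
unperturbed Poisson process is itself a model, which we denote by
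$\omega^\bullet$.

A \emph{path} is the graph of a $1$-Lipschitz function $x=\pi(t)$,
$t_1\le t\le t_2$, in the domain. Its \emph{weight} is the mass that it
carries at times in $(t_1,t_2]$, minus $2(t_2-t_1)$. By a \emph{pair} we mean
two points $p,q$ such that there is a path from $p$ to $q$. The passage time
$\cL(p;q)$ is the largest weight of such a path, and a maximizer is a
\emph{geodesic}. Superscripts indicate the model. For integers $n$ put
\[
 \cL_n=\cL((0,0);(0,n)),\qquad L_n=\cL_n+2n,\qquad \chi_n=\cL_n/n^{1/3}.
\]
Thus $L_n$ is the mass of the heaviest chain in the square or in the triangle.
In the half-plane $L_n^\circ$ has the law of $\ell^\triangle_{n-2w}$. By
superadditivity and Theorem \ref{input},
\[
 \Delta:=\lim_{n\to\infty}\E\cL_n/n=\sup_n\E\cL_n/n\ge0 .
\]
We measure the effect of the defect on all passage times at once by
\[
 G_n=\sup\{\cL(p;q)-\cL^\circ(p;q):\ p,q\text{ a pair with times in }[0,n]\}.
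\]

\subsection{The square}

\begin{thm}\label{square}
In the plane, let $\zeta$ be any defect with $\Delta=0$. Then
$G_n/n^{1/3}\to0$ in every $L^\nu$, and $\chi_n\Rightarrow F_2$ with
convergence of all moments.
\end{thm}

The theorem applies to $\omega^\bullet$ as well. So all passage times of
$\omega$ and $\omega^\bullet$ up to time $n$ agree to within $o(n^{1/3})$. In
particular $\omega$ inherits the convergence of $\omega^\bullet$ to the
directed landscape \cite{DV}.

\begin{cor}\label{strip}
Let $w>0$, and give mass $u\ge0$ to the points of $\omega^\bullet$ in
$\Sigma$. Then $\chi_n\Rightarrow F_2$ for $u\le1$, and $\Delta>0$ for $u>1$.
\end{cor}

The second assertion is a variant of the theorem of \cite{BSS}.

\subsection{The triangle}

\begin{thm}\label{triangle}
In the half-plane, let $\zeta$ be a defect that is not almost surely zero.
There is $u_c\in(0,\infty)$ such that the following hold for the model
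$\omega^\circ+u\zeta$.
\begin{enumerate}
\item[(i)] If $0\le u<u_c$, then $G_n/n^{1/3}\to0$ in every $L^\nu$, and
$\chi_n\Rightarrow F_4$ with convergence of all moments.
\item[(ii)] If $u=u_c$, then $\chi_n$ is bounded in every $L^\nu$, and
$\liminf_n\E\chi_n>\int x\,dF_4(x)$.
\item[(iii)] If $u>u_c$, then $\Delta>0$.
\end{enumerate}
\end{thm}

\subsection{Pinned models}

\begin{thm}\label{normal}
In either domain, if $\Delta>0$, then there is $\sigma\in(0,\infty)$ such that
$(L_n-(2+\Delta)n)/(\sigma\sqrt n)\Rightarrow N(0,1)$.
\end{thm}

This is the analogue of the result of \cite{G}. We give a short proof to
complete the classification.

\section{Estimates for passage times}\label{sec:est}

When several models occur together they share $\omega^\circ$, and their defects
are jointly i.i.d.\ over the cells. For a time interval $I$ let $G^{B,A}(I)$
be the supremum of $\cL^B-\cL^A$ over pairs with times in $I$. We write
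$G_m^{B,A}$ when $I=[0,m]$, and $G(I)$ for the gain of a given model over
$\omega^\circ$. Cutting a geodesic at a given time shows that $G^{B,A}(I)$ is
subadditive in $I$.

We often cut a path at its first and last visits to the region where two
environments differ. This shows, for example, that the supremum defining
$G^{B,A}(I)$ may be restricted to pairs in $\Sigma'=\{|x|\le w+1\}$.

\begin{lem}\label{gain}
There is $C_0$ such that
\begin{equation}\label{sandwich}
 \Delta n\le\E G_n\le\E\cL_n+C_0n^{1/3}\le\Delta n+C_0n^{1/3}.
\end{equation}
Call a model \emph{tame up to $n$} if $\E G_m\le(C_0+1)m^{1/3}$ for all
$m\le n$. In that case $\|G_m\|_\nu\le C_\nu m^{1/3}$ for all $m\le n$.
\end{lem}

In particular a model with $\Delta=0$ is tame up to every $n$.

\begin{proof}
Let $\Xi_n$ be the supremum of $-\cL^\circ$ over pairs in $\Sigma'$ with times
in $[0,n]$. At bounded cost the endpoints can be moved to the line $x=0$ and
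to integer times. The interval between them is a union of dyadic intervals, at
most two of each length. By superadditivity and Theorem \ref{input}, for
$\nu>3$,
\begin{equation}\label{Xi}
 \|\Xi_n\|_\nu\le C+C_\nu\sum_{2^k\le n}2^{k/3}(n/2^k)^{1/\nu}
 \le C_\nu n^{1/3}.
\end{equation}

The first inequality in \eqref{sandwich} follows from
$\E\cL_{kn}\le\E\cL^\circ_{kn}+k\E G_n$, and the last from the definition of
$\Delta$. Put $w'=\lceil w\rceil+1$. Any pair in $\Sigma'$ with times in
$[w',n-w']$ can be joined to $(0,0)$ and $(0,n)$. Hence
$\cL_n\ge G([w',n-w'])-3\Xi_n$, which gives the middle inequality.

For the last assertion let $\nu>3$ and $M=\max_{m\le n}m^{-1/3}\|G_m\|_\nu$.
This is finite, since $G_m$ is at most the mass of the defect up to time $m$.
For $m\ge k$, split $[0,m]$ into $k$ nearly equal integer intervals.
Rosenthal's inequality for independent nonnegative variables gives
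\[
 m^{-1/3}\|G_m\|_\nu\le C_\nu\bigl(k^{2/3}+k^{1/\nu-1/3}M\bigr).
\]
Fix $k$ so that the coefficient of $M$ is at most $1/2$. The values $m<k$ are
bounded directly, so $M\le C_\nu$.
\end{proof}

For a pair with displacement $(x,t)$ set
\[
 \psi(p;q)=2t-2\sqrt{t^2-x^2},\qquad R=\cL+\psi .
\]
A \emph{block} $I$ is a time interval with integer endpoints, of length $r$.
\emph{In the units of $I$}, time is mapped affinely so that $I=[0,1]$, the
coordinate $x$ is divided by $r^{2/3}$, and weights are divided by $r^{1/3}$.
In these units $x^2/t\le\psi\le2x^2/t$, and $\psi\to x^2/t$ locally uniformly
on $t>0$ as $r\to\infty$. Suppose that a path from $p$ to $q$ within $I$
contains a point $z$ at horizontal distance $d$ from the segment $pq$. Since
$\psi-x^2/t$ is convex and homogeneous,
\begin{equation}\label{convex}
 \psi(p;z)+\psi(z;q)\ge\psi(p;q)+4d^2 .
\end{equation}

For the rest of this section we use the units of $I$, and models are tame up
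to $r$. Let $Q_y$ be the part of the domain in $[-y,y]\times I$, and let
$Z(y)$ be the supremum of $|R|$ over all pairs in $Q_y$.

\begin{lem}\label{unif}
For $y\ge1$ we have $\|Z(y)\|_\nu\le C_\nu y^{1/10}$.
\end{lem}

\begin{proof}
We work in the original units, with $\nu\ge20$, and begin with
$\omega^\bullet$. The first step is the usual chaining argument; compare
\cite{BSS}.

Consider pairs in a box of size $Cs^{2/3}\times Cs$ whose times differ by at
least $s\ge1$. We claim that $\|\sup|R^\bullet|\|_\nu\le C_\nu s^{1/3}$. For
bounded $s$ this is clear. For $k\ge0$ with $8^k\le s/10$, choose
$p_k\in4^k\Z\times8^k\Z$ within horizontal distance $4^k$ of $p$, and later
than $p$ by a time in $[8^k,2\cdot8^k]$. Choose $q_k$ before $q$ in the same
way. Join $p,p_0,p_1,\dots,q_1,q_0,q$ in this order. There are at most
$C(s/8^k)^{5/3}$ possible links between grid points at level $k$. The passage
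time of each has norm at most $C_\nu2^k$, by Theorem \ref{input}, because the
law of a longest chain in a rectangle depends only on the area. Summing as in
\eqref{Xi} gives the lower bound. For the upper bound take fixed points $p_-$
and $q_+$ at time distance $Cs$ before and after the box, and use
\[
 \cL(p;q)\le\cL(p_-;q_+)-\cL(p_-;p)-\cL(q;q_+).
\]

The maps $(a,b)\mapsto(e^\beta a,e^{-\beta}b)$ preserve the law of
$R^\bullet$. Write the displacement of a pair in $Q_y$ as
$(\tau\sinh\beta,\tau\cosh\beta)$, and suppose $s\le\tau<2s$ with $s\ge1$
dyadic. Round $\beta$ towards zero to a multiple of $s^{-1/3}$. There are at
most $Cy(r/s)^{2/3}$ possible values. In the corresponding frame the pair is of
the kind just considered. Tile that frame by boxes of size $s^{2/3}\times s$.
In the original frame a tile has width at most $5yr^{2/3}$ and duration at most
$2r$. By comparing areas, at most $Cy(r/s)^{5/3}$ tiles meet $Q_y$. Therefore
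\[
 \Bigl\|\sup|R^\bullet|\Bigr\|_\nu
 \le C_\nu\sum_s\bigl(y^2(r/s)^{7/3}\bigr)^{1/\nu}s^{1/3}
 \le C_\nu y^{1/10}r^{1/3}.
\]
Pairs with $\tau<1$ are covered by moving $q$ forward in time until $\tau=1$.

For a general model in either domain, $\cL\le\cL^\bullet+G(I)$. Cutting an
$\omega^\bullet$-geodesic at its first and last visits to $\Sigma'$ gives
$\cL\ge\cL^\circ\ge\cL^\bullet-\Xi_r-\sup_{\Sigma'}\cL^\bullet$. Now apply
Lemma \ref{gain} and \eqref{Xi}.
\end{proof}

We need a version that depends only on bounded parts of the environment. Call
$16,64,256,\dots$ the \emph{levels}.

\begin{lem}\label{local}
For each level $y$ there is an event $H_y$, determined by the environment in
$Q_y$, with $\Pr(H_y)\le C_\nu y^{-\nu}$ and the following property. Let
$Y=Y(I)$ be the least level such that no $H_y$ with $y\ge Y$ occurs. For every
level $y\ge Y$, geodesics between points of $Q_{y/4}$ stay in $Q_y$, and
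$Z(y/4)\le y$. In particular $Z(y)\le16y$ for all real $y\ge Y$.
\end{lem}

\begin{proof}
Let $\cL_y$ be the passage time over paths that stay in $Q_y$. Let $H_y$ be
the event that $\cL_y+\psi>y$ for some pair in $Q_y$, or $\cL_y+\psi<-y$ for
some pair in $Q_{y/4}$. If $Z(y)\le y$, then by \eqref{convex} no geodesic
between points of $Q_{y/4}$ reaches $|x|=y$, and $H_y$ does not occur. This
bounds $\Pr(H_y)$.

Now let $y\ge Y$, and take a geodesic between points of $Q_{y/4}$. Let
$y'\ge y$ be the least level for which it lies in $Q_{y'}$. If $y'>y$, then it
has a point at distance at least $3y'/16$ from its chord. By \eqref{convex},
$4(3y'/16)^2\le2y'+y$, which is false for $y'\ge64$.
\end{proof}

\begin{lem}\label{cont}
Fix $y\ge1$ and $\eta>0$.
\begin{enumerate}
\item[(i)] For $1/r\le\epsilon\le1$, the probability that $|R|>\epsilon^{1/4}$
for some pair in $Q_y$ with time difference at most $\epsilon$ is at most
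$C_\nu(y)\epsilon^\nu$.
\item[(ii)] There is $\eta'>0$ such that, for large $r$ and with probability at
least $1-\eta$, we have $|R(p;q)-R(p';q')|\le\eta$ for all pairs in $Q_y$ with
$|p-p'|_\infty,|q-q'|_\infty\le\eta'$.
\item[(iii)] There is $\eta'>0$ such that, for large $r$ and in the original
units, the bounds $\E(\cL_m-\cL_m^\circ)\le\eta'r^{1/3}$ for
$\eta'r\le m\le r$ imply $\E G_r\le\eta r^{1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), cover $I$ by $O(1/\epsilon)$ overlapping blocks of length of order
$\epsilon$. On each, Lemma \ref{unif} bounds the norm of the supremum by
$C_\nu\epsilon^{1/3}(y\epsilon^{-2/3})^{1/10}=C_\nu(y)\epsilon^{4/15}$.

For (ii), we may assume that geodesics between points of $Q_y$ stay in a fixed
larger box. In that box we may assume that $|R|$ is small for all pairs with
time difference at most $4\epsilon$. This disposes of pairs with time
difference at most $3\epsilon$. For the others, let $z,z'$ be the points of a
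geodesic at time $\epsilon$ after $p$ and at time $\epsilon$ before $q$. Then
$\cL(p';q')\ge\cL(p';z)+\cL(z;z')+\cL(z';q')$. The first and last terms are
close to $\cL(p;z)$ and $\cL(z';q)$, by the continuity of $\psi$. Exchanging
the two pairs gives the other inequality.

For (iii), apply (ii) to $\cL$ and $\cL^\circ$. Up to an error that is small
in $L^1$, $G(I)$ is the maximum of $\cL-\cL^\circ$ over pairs from a finite
grid of integer times on the line $x=0$.
\end{proof}

\section{Visits to the diagonal}\label{sec:visits}

Let $A$ be a model that is tame up to $n$. We consider paths from $o=(X,0)$ to
$o'=(X,n)$, where $X$ is independent of the environment. Unless stated
otherwise, $X=0$. Put $\Lambda=\cL^A(o;o')$, and select a geodesic $\gamma$ by
a measurable rule that commutes with translations.

The blocks of \emph{generation} $j$ have endpoints $\lfloor i2^{-j}n\rfloor$,
$0\le i\le2^j$. Their lengths differ from $r_j=2^{-j}n$ by at most one, and we
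ignore this rounding. We use only generations with $r_j\ge r_0$, where $r_0$
is a large constant. For a block $I$ define, in its units,
\[
 V_I(y)=\{\cL^A(o;z)+\cL^A(z;o')\ge\Lambda-y\ \text{ for some }z\in Q_y\}.
\]
We call $V_I=V_I(1)$ a \emph{visit}. It occurs whenever $\gamma$ meets
$\Sigma$ during $I$. With sums taken over the blocks of generation $j$, set
\[
 N_j=2^{-j/3}\sum_I\Pr(V_I),\qquad
 \hN_j=\max\Bigl(4^{-j},\ \max_{i\le j}4^{i-j}N_i\Bigr).
\]
Call $j$ a \emph{record} if $\hN_j=N_j$. Either $\hN_j=4^{-j}$, or
$\hN_j=4^{i-j}N_i$ for a record $i$. Hence
\begin{equation}\label{records}
 \sum_{j\le J}\hN_j\le\frac43\Bigl(1+\sum_{\text{records }j\le J}N_j\Bigr).
\end{equation}

The first proposition says that a defect can affect the fluctuations only if
there are many visits.

\begin{prop}\label{upper}
Let $g_j$ be the largest value of $\E G^{A,\circ}(I)$ in generation $j$, in
the units of $I$. Then
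\[
 n^{-1/3}\,\E\bigl(\cL^A-\cL^\circ\bigr)(o;o')
 \le2^{-j/3}\sum_I\E\bigl[G^{A,\circ}(I);V_I\bigr]\le Cg_j^{1/8}\hN_j .
\]
\end{prop}

The second says that a positive fraction of the visits allow a detour. A
\emph{$P$-stretch} in $I$ is a pair $p,q$ on $\gamma$, with times in
$[0.1,0.3]$ and $[0.7,0.9]$, between which $\gamma$ stays in $P/2\le x\le2P$.
Here we use the units of $I$. Observe that
\begin{equation}\label{disjoint}
 \text{$P$-stretches whose generations differ by at least $4$ are disjoint in
 time,}
\end{equation}
because they lie at different distances from the diagonal.

\begin{prop}\label{detour}
For $D\ge1$ there are $P,c,r_0$ such that the following hold whenever
$r_j\ge r_0$ and $\hN_j\le DN_j$.
\begin{enumerate}
\item[(i)] We have $2^{-j/3}\sum_I\Pr(T_I)\ge cN_j$, where $T_I$ is the event
that $I$ contains a $P$-stretch $p,q$ with
\[
 \cL^\circ(p;(0,0.4))+\cL^\circ((0,0.6);q)\ge\cL^A(p;q)-100P^2 .
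\]
\item[(ii)] For $\delta\in(0,1]$ there are $K,c',r_0'$, depending on $D$ and
$\delta$, with the following property. Let $r_j\ge r_0'$, and let $B$ be tame
up to $n$. Suppose that
\[
 \E G^{B,A}_m\ge\delta m^{1/3}\ \text{ for some }
 m\in\Bigl[\frac{r_j}{2K},\frac{r_j}K\Bigr],\qquad
 \E G^{A,B}_{\lceil r_j\rceil}\le c'r_j^{1/3}.
\]
Then $2^{-j/3}\sum_I\Pr(T'_I)\ge c'N_j$, where $T'_I$ is the event that $I$
contains a $P$-stretch $p,q$ with $\cL^B(p;q)\ge\cL^A(p;q)+c'$.
\end{enumerate}
The events $T_I$ and $T'_I$ are written in the units of $I$.
\end{prop}

Both propositions are proved in Section \ref{sec:resample}. Their constants do
not depend on $n$, $j$ or the law of $X$.

Let $\mathcal J$ be a set of generations to which (ii) applies. Keep the
residue class modulo $4$ with the largest sum of $N_j$. In each of its blocks
where $T'_I$ occurs, replace the stretch by a $B$-geodesic. By
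\eqref{disjoint} these replacements are compatible. Thus
\begin{equation}\label{sum}
 \E\cL^B(o;o')\ge\E\Lambda+\frac{c'^2}4\,n^{1/3}\sum_{j\in\mathcal J}N_j
 -\E(\zeta^A-\zeta^B)_+(\gamma).
\end{equation}

\section{Proofs of Theorems \ref{square} and \ref{triangle}}\label{sec:pf}

We write $A\le B$ if $\zeta^A\le\zeta^B$.

\begin{prop}\label{nophase}
Let $A\le B$ be models with $\Delta^B=0$, and suppose that
$\liminf_m m^{-1/3}\E G^{B,A}_m>0$. Then $\E G_n^{A,\circ}=o(n^{1/3})$.
\end{prop}

\begin{proof}
Proposition \ref{detour}(ii) applies, with $D=1$, to every record $j\le J$,
where $J=\log_2n-O(1)$. The last term of \eqref{sum} vanishes,
$\E\cL_n^B\le0$, and $\E\Lambda\ge-Cn^{1/3}$. So the sum of $N_j$ over these
records is bounded. By \eqref{records}, some $j\le J$ has $\hN_j\le C/J$.
Proposition \ref{upper} now gives
$\E(\cL^A_n-\cL^\circ_n)\le Cn^{1/3}/\log n$. Apply Lemma \ref{cont}(iii).
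\end{proof}

\begin{cor}\label{ray}
If $\omega^\circ+\zeta$ has $\Delta=0$, then for every $u\in[0,1)$ the model
$\omega^\circ+u\zeta$ has $\E G_n=o(n^{1/3})$, provided that
$\omega^\circ+\zeta$ satisfies $\liminf_m m^{-1/3}\E G_m>0$.
\end{cor}

\begin{proof}
The passage time $\cL^u$ of $\omega^\circ+u\zeta$ is a maximum of affine
functions of $u$. Hence $\cL^1-\cL^u\ge(1-u)(\cL^1-\cL^0)$, and Proposition
\ref{nophase} applies.
\end{proof}

In both theorems it is enough to prove $\E G_n=o(n^{1/3})$ in order to obtain
the stated limits. Lemma \ref{gain} then gives convergence in every $L^\nu$.
The limit laws follow from Theorem \ref{input}, where in the plane we also use
the conclusion for $\omega^\bullet$.

\subsection{The triangle}

We first show that a defect which is weak on one scale stays weak.

\begin{lem}\label{stable}
There are $\delta_0>0$ and $r_1$ with the following property. If a half-plane
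model $A$ is tame up to $n$, and $\E G_r\le\delta_0r^{1/3}$ for some
$r\in[r_1,n/2]$, then
\[
 \E(\cL^A_n-\cL_n^\circ)\le Cn^{1/3}/\log(n/r).
\]
\end{lem}

\begin{proof}
Choose $J$ with $r/2<r_J\le r$, so that $g_J\le2\delta_0$. Add an independent
Poisson process in $x<-w$. Together with $\omega^\circ$ it forms a planar
environment $\tilde\omega\le\omega^\bullet$, so $\E\tilde\cL_n\le0$. We build a
path for $\tilde\omega$ from $\gamma$.

Take the records $j\le J$ in the residue class modulo $4$ with the largest sum
of $N_j$. Suppose that $T_I$ occurs for one of their blocks. Consider the
passage time from $(0,0.4)$ to $(0,0.6)$ within the left half-plane. It is
independent of $A$. Since $F_4<1$, it exceeds $100P^2+1$ with probability at
least $c$. When it does, we replace the stretch by a detour through the left
half-plane, and gain at least $1$ in the units of $I$.

What remains of $\gamma$ has at most three pieces in each block $I$ of
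generation $J$. Replace each piece that meets $\Sigma$ by an
$\omega^\circ$-geodesic. This loses at most $3G(I)1_{V_I}$. By Proposition
\ref{upper},
\[
 0\ge n^{-1/3}\E\cL^A_n+c\sum_{\text{records }j\le J}N_j
 -C\delta_0^{1/8}\hN_J .
\]
The first term is bounded below. If $\delta_0$ is small, \eqref{records} gives
$\sum_{j\le J}\hN_j\le C$. Apply Proposition \ref{upper} to the generation
with the smallest $\hN_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangle}]
We indicate the dependence on $u$ in parentheses. The function $\Delta(u)$ is
nondecreasing and is a supremum of continuous functions. It is positive for
large $u$, since a path can collect an atom from every $k$th cell that has
one, for a fixed $k$. So $u_c=\sup\{u:\Delta(u)=0\}$ is finite, and
$\Delta(u_c)=0$. This gives (iii), and the boundedness in (ii).

We claim that
\begin{equation}\label{critical}
 \E G_r(u_c)\ge\delta_0r^{1/3}\qquad\text{for all }r\ge r_1,
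\end{equation}
with constants chosen uniformly for $u\le u_c+1$. Suppose that this fails for
some $r$. Then $\E G_r(u)\le\delta_0r^{1/3}$ for $u$ slightly larger than
$u_c$. Since $\Delta(u)>0$, there is a largest $n=n(u)$ up to which this model
is tame. By continuity in $u$ and \eqref{sandwich}, $n(u)\to\infty$ as
$u\downarrow u_c$. By maximality, $\E G_n(u)\ge n^{1/3}-C$. But Lemmas
\ref{stable} and \ref{cont}(iii) give $\E G_n(u)=o(n^{1/3})$. This proves
\eqref{critical}.

Since $G_r(0)=0$, it follows that $u_c>0$. Corollary \ref{ray} now gives (i).
For (ii), take $A=\omega^\circ$ and $B=\omega^\circ+u_c\zeta$. We have
$N_0=\hN_0=1$. By \eqref{critical}, we may use \eqref{sum} with
$\mathcal J=\{0\}$ for all large $n$. It gives
$\E\cL_n(u_c)\ge\E\cL^\circ_n+cn^{1/3}$.
\end{proof}

\subsection{The square}

\begin{proof}[Proof of Theorem \ref{square}]
\emph{Step 1: visits of the Poisson geodesic.} Let $A=\omega^\bullet$, and let
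$X$ be uniform on $[-\theta n^{2/3},\theta n^{2/3}]$. The translated geodesic
$\gamma-X$, with its Poisson points, is independent of $X$. Hence
\begin{equation}\label{loctime}
 \E\zeta^\bullet(\gamma)\le2wn^{1/3}/\theta .
\end{equation}
For the same reason a block of generation $i$ contains a $P$-stretch with
probability at most $C2^{-2i/3}/\theta$. By Proposition \ref{detour}(i), every
record has $N_i\le C/\theta$. Therefore
\begin{equation}\label{Nup}
 \hN_j\le1+C/\theta .
\end{equation}
If $\theta$ is a large constant, then by Lemma \ref{local}, $\gamma$ stays
within $\theta n^{2/3}/2$ of $X$ with probability at least $3/4$. Averaging
over $X$ then gives
\begin{equation}\label{Nlow}
 N_j\ge1/(2\theta).
\end{equation}

\emph{Step 2: $\E G_n^{\bullet,\circ}=o(n^{1/3})$.} By Lemma \ref{cont}(iii)
it suffices to show $\E(\cL^\bullet_n-\cL^\circ_n)=o(n^{1/3})$. We use Step 1
with small $\theta$. By Lemmas \ref{unif} and \ref{cont}(ii), for large $n$
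the shift by $X$ changes the expected passage time of an unpinned model by at
most $e(\theta)n^{1/3}$, where $e(\theta)\to0$ as $\theta\to0$. There are two
cases.

Suppose that $\liminf_m m^{-1/3}\E G_m^{\bullet,\circ}=0$. Given $\delta>0$,
every large $n$ then has a generation with $g_j\le\delta$. By Proposition
\ref{upper} and \eqref{Nup},
\[
 \limsup_n n^{-1/3}\E(\cL^\bullet_n-\cL^\circ_n)
 \le2e(\theta)+C\delta^{1/8}(1+1/\theta).
\]
Let $\delta\to0$ and then $\theta\to0$.

Suppose instead that the lower limit is positive. By Corollary \ref{ray}, the
model $\omega^\circ+u\zeta^\bullet$ has $\E G_n=o(n^{1/3})$ for every $u<1$.
In this model the path $\gamma$ has weight
$\Lambda-(1-u)\zeta^\bullet(\gamma)$. By \eqref{loctime},
\[
 \limsup_n n^{-1/3}\E(\cL^\bullet_n-\cL^\circ_n)
 \le2e(\theta)+2w(1-u)/\theta .
\]
Let $u\to1$ and then $\theta\to0$.

\emph{Step 3: a general model $B$ with $\Delta=0$.} Since
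$G^{B,\circ}\le G^{B,\bullet}+G^{\bullet,\circ}$, it remains to show that
$\E G_m^{B,\bullet}=o(m^{1/3})$. Suppose that
$\E G_m^{B,\bullet}\ge\delta m^{1/3}$ for infinitely many $m$. Use Step 1 with
a large fixed $\theta$. By \eqref{Nup} and \eqref{Nlow}, all generations
satisfy $\hN_j\le DN_j$ for a fixed $D$. By Step 2,
$\E G_r^{\bullet,B}\le\E G_r^{\bullet,\circ}=o(r^{1/3})$. So Proposition
\ref{detour}(ii) applies to a set $\mathcal J$ of generations whose size tends
to infinity with $n$. By \eqref{sum}, \eqref{loctime} and \eqref{Nlow},
$n^{-1/3}\E\cL^B(o;o')\to\infty$. This contradicts Lemma \ref{unif}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strip}]
For $u\le1$ the model is dominated by $\omega^\bullet$, so $\Delta=0$. Let
$u>1$, and use Step 1 with large $\theta$. For large $n$, with probability at
least $1/2$, the geodesic $\gamma$ has at least $n$ points and stays within
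$\theta n^{2/3}/2$ of $X$. So $\E\zeta^\bullet(\gamma)\ge wn^{1/3}/(2\theta)$.
Since $\E G_n\ge(u-1)\E\zeta^\bullet(\gamma)$, Theorem \ref{square} shows that
$\Delta>0$.
\end{proof}

\section{Asymptotics for $\Delta>0$}\label{sec:pinned}

\begin{proof}[Proof of Theorem \ref{normal}]
Resample the environment in one unit interval of time. Then $L_n$ changes by
at most the largest mass that a path can collect during that interval, in
either version. This mass has $L^4$ norm at most $Cn^{0.01}$. Burkholder's
inequality gives $\|L_n-\E L_n\|_4\le Cn^{0.51}$.

Split $[0,n]$ into $k$ integer intervals. Let $U\ge0$ be the excess of $\cL_n$
over the sum of the $k$ independent passage times between the division points
on $x=0$. By \eqref{sandwich}, $0\le\Delta m-\E\cL_m\le C_0m^{1/3}$. Hence
$\E U\le C_0k^{2/3}n^{1/3}$.

For $k=2$ we get $\|U\|_2\le\|U\|_1^{1/3}\|U\|_4^{2/3}\le Cn^{0.46}$. Therefore
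\[
 |\Var L_{m+m'}-\Var L_m-\Var L_{m'}|\le C(m+m')^{0.97}.
\]
By the subadditive lemma with an error term, $\Var L_n/n$ converges to a
finite limit $\sigma^2$. Now take $k=\lfloor n^{0.1}\rfloor$ nearly equal
intervals. Then $\E U=O(n^{0.4})$, and Lyapunov's condition holds with fourth
moments. This proves the theorem provided that $\sigma>0$.

Let $k_1<k_2<\cdots$ index the cells of $\Sigma$ met by the geodesic. The
defect mass on the geodesic is at least $L_n-L_n^\circ$, whose mean is at least
$\Delta n/2$ for large $n$. By the Cauchy--Schwarz inequality, the expected
number of these cells is at least $cn$. Fix an integer $l\ge2w+4$, and call
$k_i$ \emph{central} if $k_{i+l}-k_{i-l}\le C_1$. At most $2ln/C_1+2l$ of the
$k_i$ are not central. So for large $C_1$ there are at least $cn$ integers $k$,
each of which is central with probability at least $c$.

For such $k$, let $E_k$ be the event that $(w+1,w+2]\times(k-1,k]$ contains a
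chain of $M$ Poisson points. This event is increasing. By the Harris
inequality and Strassen's theorem, conditioning on it can be realized by
adding points. If $k$ is central, the geodesic can then be diverted through
the chain between the cells $k_{i-l}$ and $k_{i+l}$. The mass that is lost lies
in a bounded neighborhood of $(0,k)$. Hence
$\E[L_n\mid E_k]-\E L_n\ge cM-C\ge1$ for a large fixed $M$. The events $E_k$
are independent, so Bessel's inequality gives
$\Var L_n\ge\sum_k\Pr(E_k)\ge cn$.
\end{proof}

\section{Resampling analysis}\label{sec:resample}

We keep the notation of Section \ref{sec:visits}. For a family $E=(E_I)$ of
events indexed by the blocks of generation $j$, set
\[
 S_j(E)=2^{-j/3}\sum_I\Pr(V_I\cap E_I),\qquad |E|=\max_I\Pr(E_I).
\]

\subsection{Visits to atypical blocks}

If $y=2^k$ and $3k\le j$, then $V_I(y)$ implies a visit to the ancestor of $I$
in generation $j-3k$. Hence $2^{-j/3}\sum_I\Pr(V_I(y))\le y^2N_{j-3k}$. If
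$3k>j$, the left side is at most $2^{2j/3}\le y^2$. In both cases the bound is
at most $y^8\hN_j$. Thus for all $y\ge1$,
\begin{equation}\label{toler}
 2^{-j/3}\sum_I\Pr(V_I(y))\le Cy^8\hN_j .
\end{equation}

\begin{lem}\label{decouple}
Consider a bounded number of models, all tame up to $n$.
\begin{enumerate}
\item[(i)] If $E_I$ is determined by the environments in $Q_{y_1}$, $y_1\ge1$,
and by independent auxiliary variables, then $S_j(E)\le Cy_1^8|E|^{1/2}\hN_j$.
\item[(ii)] For each of the models, $S_j(\{Y>y\})\le C_\nu y^{-\nu}\hN_j$.
\item[(iii)] If $E_I$ is determined by the passage times between points of
$Q_{y_1}$, then $S_j(E)\le C(y_1)|E|^{1/4}\hN_j$.
\end{enumerate}
Part (iii) also holds for an environment that is modified within $Q_{y_1}$,
using the environment there and auxiliary variables, if its law has density at
most $C$ with respect to the original law.
\end{lem}

\begin{proof}
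(i) We may take $y_1$ to be a level. For each level $y\ge y_1$, let
$\omega^{[y]}$ be the environment of $A$ with $Q_y$ resampled. We use a
\emph{different} independent sample for each $y$. For $y>y_1$, let $\bar H_y$
be the event that $H_y$ occurs for $A$ or for some $\omega^{[y']}$ with
$y'<y$. Then $\Pr(\bar H_y)\le C_\nu y^{-\nu}$. Let $\bar H_{y_1}$ be the sure
event. By construction, $E_I\cap\bar H_y$ is independent of $\omega^{[y]}$.

Almost surely there is a largest $y$ for which $\bar H_y$ occurs. For this
$y$, both $A$ and $\omega^{[y]}$ have $Y\le4y$, and hence $Z(y)\le4y$. Cut
paths at their first and last visits to $Q_y$. This shows that all passage
times of the two environments differ by at most $8y$. So if $V_I$ occurs for
$A$, then $V_I(25y)$ occurs for $\omega^{[y]}$. It follows that
\[
 \Pr(V_I\cap E_I)\le\sum_{y\ge y_1}\Pr(E_I\cap\bar H_y)\Pr(V_I(25y)).
\]
For $y>y_1$ the first factor is at most $C|E|^{1/2}y^{-9}$. Sum over $I$ and
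use \eqref{toler}.

(ii) Apply (i) to each $H_{y'}$ with $y'>y/4$, and sum.

(iii) Let $y\ge4y_1$ be a level. Let $E'_I$ be the event obtained from $E_I$
by using only paths in $Q_y$. The two events agree if every model has
$Y\le y$. By (i) and (ii),
\[
 S_j(E)\le C_\nu\bigl(y^8(|E|+y^{-\nu})^{1/2}+y^{-\nu}\bigr)\hN_j .
\]
Take $y$ of order $y_1|E|^{-1/32}$. For a modified environment the
probabilities of the events $H_y$ change by a bounded factor, and the proof is
the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
In each block where $\gamma$ meets $\Sigma$, replace it by an
$\omega^\circ$-geodesic. This gives the first inequality. The variable $G(I)$
is determined by passage times in $Q_1$. By Lemma \ref{decouple}(iii), the
middle expression is at most
\[
 C\hN_j\int_0^\infty\max_I\Pr(G(I)>s)^{1/4}\,ds .
\]
By Markov's inequality and Lemma \ref{gain}, the integrand is at most
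$(g_j/s)^{1/8}\min(1,Cs^{-2})$.
\end{proof}

When $V_I$ occurs, choose a path $\pi_I$ from $o$ to $o'$ that meets $Q_1$ and
has weight at least $\Lambda-1$. We show that it is rarely steep.

\begin{lem}\label{steep}
Let $E_I$ be the event that $\pi_I$ leaves $Q_{M+1}$ during $I$. For large $M$
we have $S_j(E)\le CM^{-1}\hN_j$.
\end{lem}

\begin{proof}
Let $I=I_0\subset I_1\subset\dots\subset I_j=[0,n]$ be the ancestors of $I$.
Let $d_k$ be the length of the range of $\pi_I$ on $I_k$, in the units of
$I_k$. Choose $k$ to maximize $2^{-k/12}d_k$. On $E_I$ we have
$d_k\ge2^{k/12}M$.

Suppose that $k<j$ and $Y(I_{k+1})\le d_k$. Since $d_{k+1}\le2^{1/12}d_k$, the
path lies in $Q_{2d_k}$ during $I_{k+1}$. Its weight there is within $1$ of
the optimum. By \eqref{convex} and Lemma \ref{local}, it stays within
$5\sqrt{d_k}$ of its chord. Comparing its ranges on $I_k$ and $I_{k+1}$ gives
\[
 2^{-2/3}d_k\le\tfrac12d_{k+1}+10\sqrt{d_k}\le2^{-11/12}d_k+10\sqrt{d_k},
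\]
which is false for large $M$. If $k=j$ and $Y(I_j)\le d_j$, the chord is
vertical and we get $d_j\le10\sqrt{d_j}$, which is also false.

So $V_I\cap E_I$ implies that $Y(I_k)>2^{k/12}M/2$ for some $k$. Also
$V_I\subset V_{I_k}$ and $\hN_{j-k}\le4^k\hN_j$. By Lemma \ref{decouple}(ii),
\[
 S_j(E)\le C_\nu\sum_{k\ge0}2^{2k/3}(2^{k/12}M)^{-\nu}4^k\hN_j .\qedhere
\]
\end{proof}

\subsection{Inserting a point mass}

In the units of $I$, a point mass of prescribed size can be imitated by a
change of the Poisson process that has bounded density.

\begin{lem}\label{spike}
Fix $z=(x_0,t_0)$ with $x_0>0$ and $0<t_0<1$. Fix $h_{\max}\ge1$,
$\epsilon>0$ and a small $\rho>0$. Let $U$ be the closed square with center
$z$ and half-side $\rho$. There are $k_*$ and $C_*$ such that the following
holds for large $r_j$. There are environments
$\omega^{(1)},\dots,\omega^{(k_*)}$, each obtained from $A$ by adding points
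of unit mass inside $U$, by a rule that depends only on the Poisson points in
$U$ and on auxiliary variables. The new configurations in $U$ have density at
most $C_*$ with respect to the Poisson law. Outside events $E_I$ with
$S_j(E)\le\epsilon\hN_j$, every $h\in[1,h_{\max}]$ admits an index $k$ such
that
\begin{enumerate}
\item[(a)] $\cL^{(k)}\le\cL^A+h+\rho$ for all pairs;
\item[(b)] some path in $U$ has $\omega^{(k)}$-weight at least $h-\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau$ be small and $k_*=\lceil(h_{\max}+1)\tau^{-1/3}\rceil$. Consider
the boxes
\[
 U_k=\{|x-x_0|\le C_1\tau^{2/3}\}\times(t_0+(k-1)\tau,\ t_0+k\tau],
 \qquad1\le k\le k_* .
\]
Their total duration $\tau'=k_*\tau$ tends to zero with $\tau$, so they lie in
$U$. Consider the event that a path within $U_k$, from the bottom center to
the top center, has weight at least $\tau^{1/3}$. If $C_1$ is large and
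$\tau r_j$ is large, then by Theorem \ref{input} and Lemma \ref{local} this
event has probability at least an absolute constant $c$. It is increasing. By
the Harris inequality and Strassen's theorem, conditioning on it can be
realized by adding points to $U_k$. We call this \emph{planting} $U_k$, and do
it independently for different $k$. Let $\omega^{(k)}$ have $U_1,\dots,U_k$
planted. Its density is at most $c^{-k_*}$.

Let $E_I$ be the event that one of the following fails in $Q_{x_0+1}$.
\begin{itemize}
\item In $A$, $|R|\le\tau'^{1/4}$ for all time differences at most $\tau'$.
\item In $A$, and in each environment with a single planted box,
$|R|\le\tau^{1/4}$ for all time differences at most $\tau$.
\end{itemize}
A single planting has density at most $1/c$. By Lemmas \ref{cont}(i) and
\ref{decouple}(iii), $S_j(E)\le C_\nu\tau^\nu\hN_j$.

Assume that $E_I$ does not occur, and put $h_k=\sup(\cL^{(k)}-\cL^A)$.
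Planting one box raises any passage time by at most $2\tau^{1/4}$. The boxes
occupy disjoint time intervals, so $h_k\le h_{k-1}+2\tau^{1/4}$. Joining the
planted paths gives $h_{k_*}\ge k_*\tau^{1/3}-\tau'^{1/4}\ge h_{\max}$. The
first $k$ with $h_k\ge h$ therefore satisfies (a).

Choose $p,q$ in the closure of $\bigcup U_i$ with
$(\cL^{(k)}-\cL^A)(p;q)\ge h-\rho/2$. Their times differ by at least $\tau$,
since otherwise at most two boxes would contribute. Hence
$\psi(p;q)\le C\tau^{1/3}$, and $\cL^{(k)}(p;q)\ge h-\rho$ for small $\tau$.
By (a), a path from $p$ to $q$ that leaves $U$ has weight at most
$2(h+\rho)+2\tau'^{1/4}-\rho^2/(4\tau')$, which is negative. So the geodesic
stays in $U$, and (b) holds.
\end{proof}

We refer to this operation as \emph{inserting the mass $h$ at $z$}.

\subsection{Proof of Proposition \ref{detour}}

We prove (ii) and then indicate the simpler version that gives (i). We work in
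the units of $I$.

\medskip
\emph{Choice of constants.} Call a family $E$ \emph{negligible} if
$S_j(E)\le N_j/20$. Recall that $\hN_j\le DN_j$. By Lemma \ref{decouple}, we
can choose constants in the order below so that the failure of each stated
condition is negligible, for large $r_j$.

\begin{enumerate}
\item By Lemma \ref{steep}, choose $M$ so that $\pi_I$ stays in $Q_M$ during
$I$, and $Y\le M$ for $A$ and for $\omega^\circ$. Then choose $P$ large
compared with $M$. In these two models $|R|\le32P$ on $Q_{2P}$.

\item The interval $[0.4,0.6]$ contains at least $K/6$ disjoint blocks of
original length $m$. By Lemma \ref{gain} and the Paley--Zygmund inequality,
the gain $G^{B,A}$ in each exceeds half its mean with probability at least
$c\delta^2$. These events are independent. Choose $K$ large and put
$\kappa=\delta(2K)^{-1/3}/4$. We require that some pair in $\Sigma'$, with
times in $[0.4,0.6]$, has $\cL^B-\cL^A\ge2\kappa$.

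\item Put $\eta=\kappa/100$. We require $G^{A,B}(I)\le\eta$, which is possible
if $c'$ is small. Choose $\eta'$ so that the inequality of Lemma
\ref{cont}(ii) holds in $Q_{2P}$ for $A$ and for $B$.

\item The \emph{sites} are $z_1=(P,0.2)$, $z_4=(P,0.8)$, and the points
$(\eta'/2,s)$ with $s$ in a fixed finite $\eta'/2$-dense subset of
$[0.4,0.6]$. Choose $\rho\le\min(\eta,\eta'/4)$ so small that the squares of
half-side $\rho$ about the sites occupy disjoint time intervals. We also take
$\rho$ so small that moving two sites within their squares changes $\psi$ by
at most $\eta$. By condition 3, this changes $\cL^A$ and $\cL^B$ by at most
$2\eta$. We require the conclusion of Lemma \ref{spike} at every site, with
$h_{\max}=100P^2$.
\end{enumerate}

Call a visit \emph{good} if all these conditions hold. We have removed fewer
than ten negligible families, so
\begin{equation}\label{good}
 2^{-j/3}\sum_I\Pr(\text{there is a good visit to }I)\ge N_j/2 .
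\end{equation}

\emph{The modification.} Suppose that there is a good visit to $I$. By
conditions 2 and 3 there are sites $z_2=(\eta'/2,s_2)$ and $z_3=(\eta'/2,s_3)$,
$s_2<s_3$, with
\begin{equation}\label{visible}
 \cL^B(z_2;z_3)\ge\cL^A(z_2;z_3)+\kappa .
\end{equation}
Define $h$ by
\begin{equation}\label{tune}
 \cL^A(z_1;z_2)+\cL^A(z_2;z_3)+\cL^A(z_3;z_4)+2h=\cL^A(z_1;z_4)-\kappa/2 .
\end{equation}
By condition 1, for large $r_j$,
\[
 2h=\frac{P^2}{s_2-0.2}+\frac{P^2}{0.8-s_3}+O(P).
\]
Hence $2P^2\le h\le6P^2$. Insert the mass $100P^2$ at $z_1$ and at $z_4$, and
the mass $h$ at $z_2$ and at $z_3$. The four squares avoid $\Sigma$, so this
modifies $A$ and $B$ in the same way. Let $A'$ and $B'$ be the new
environments, and let $\gamma'$ be any $A'$-geodesic from $o$ to $o'$.

\emph{The path $\gamma'$ meets the squares at $z_1$ and $z_4$.} Follow $\pi_I$
outside $I$. Inside $I$, pass through the two paths given by Lemma
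\ref{spike}(b) at $z_1$ and $z_4$. By condition 1, this gives weight at least
$\Lambda+170P^2$. By Lemma \ref{spike}(a), a path that misses one of these two
squares has weight at most $\Lambda+100P^2+2h+3\rho<\Lambda+113P^2$.

Let $p$ be the last point of $\gamma'$ in the square at $z_1$, and $q$ its
first point in the square at $z_4$. The weight of $\gamma'$ between them is at
least
\begin{equation}\label{direct}
 \cL^A(p;q)\ge\cL^A(z_1;z_4)-2\eta\ge-33P .
\end{equation}

\emph{It avoids the squares at $z_2$ and $z_3$.} By \eqref{tune}, a path from
$p$ to $q$ that meets both has weight at most
$\cL^A(z_1;z_4)-\kappa/2+8\eta$. A path that meets exactly one has weight at
most
\[
 h-\frac{4P^2}{0.6}+O(P)\le-\frac{P^2}2 .
\]
Both bounds are smaller than \eqref{direct}. So between $p$ and $q$ the path
$\gamma'$ is an $A$-geodesic, and $\cL^{A'}(p;q)=\cL^A(p;q)$. By
\eqref{convex} and condition 1, it stays within $5\sqrt P$ of its chord. Thus
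$p,q$ is a $P$-stretch.

\emph{The model $B'$ prefers the detour.} Go from $p$ to $q$ through the paths
given by Lemma \ref{spike}(b) at $z_2$ and $z_3$. Use \eqref{visible} for the
middle connection, and $\cL^B\ge\cL^A-\eta$ for the other two. By
\eqref{tune},
\[
 \cL^{B'}(p;q)\ge\cL^A(z_1;z_4)+\kappa/2-10\eta\ge\cL^{A'}(p;q)+\kappa/4 .
\]
So $T'_I$ occurs in the modified environment if $c'\le\kappa/4$.

\emph{Counting.} The sites $z_2,z_3$ and the four indices in Lemma \ref{spike}
depend on the environment, but the number of possible choices is bounded. For
each fixed choice, the law of $(A',B')$ has density at most $C_*^4$ with
respect to the law of $(A,B)$. Summing over the choices gives
\[
 \Pr(\text{there is a good visit to }I)\le C(D,\delta)\Pr(T'_I).
\]
Together with \eqref{good}, this proves (ii).

\medskip
For (i), omit conditions 2 and 3, use only the sites $z_1$ and $z_4$ with
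$\rho=0.01$, and insert the mass $100P^2$ at each. As above, $p,q$ is a
$P$-stretch, and $\cL^{A'}(p;q)=\cL^A(p;q)\le32P$. By condition 1,
\[
 \cL^\circ(p;(0,0.4))+\cL^\circ((0,0.6);q)\ge-25P^2,
\]
and adding points can only increase the left side. So $T_I$ occurs in the
modified environment, and the same count applies. \qed

\end{document}
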